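\documentclass[11pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A plurisubharmonic exhaustion function on a linear covering]
{A plurisubharmonic exhaustion function on a linear covering of a compact K\"ahler manifold}
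\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that every Galois covering of a compact K\"ahler manifold with linear Galois group carries a continuous plurisubharmonic exhaustion function. The dimension of the manifold and the characteristic of the field are arbitrary, and the group is not assumed to be reductive or discrete. Such coverings need not be holomorphically convex, so the result is a weak form of the Shafarevich conjecture which holds for all of them. As an application, the Kodaira vanishing theorem holds on these coverings.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Shafarevich \cite{Sha} asked whether the universal covering of a projective manifold is holomorphically convex. Early results on surfaces are due to Napier \cite{Nap}, among others. Later work has relied on the theory of harmonic maps of Corlette \cite{Cor}, Simpson \cite{Sim} and Gromov and Schoen \cite{GS}. Katzarkov \cite{Kat} treated nilpotent fundamental groups, and Katzarkov and Ramachandran \cite{KR} treated surfaces with reductive fundamental group. Eyssidieux \cite{Eys} settled the reductive case in all dimensions. Eyssidieux, Katzarkov, Pantev and Ramachandran \cite{EKPR} then proved the conjecture whenever the fundamental group has a faithful complex representation. Their theorem was extended to compact K\"ahler manifolds by Campana, Claudon and Eyssidieux \cite{CCE}, and to quasi-projective varieties by Bakker, Brunebarbe and Tsimerman \cite{BBT}. For faithful representations in positive characteristic, Deng and Yamanoi \cite{DY} proved the conjecture when the $\Gamma$-dimension is at most two, and announced an extension to all dimensions. A counterexample to the general conjecture is given in the recent preprint \cite{OAI}.

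The theorems of \cite{Eys}, \cite{EKPR}, \cite{CCE} and \cite{BBT} apply to coverings which trivialize a family of local systems that is closed under the operations of Hodge theory. They do not apply to the covering defined by one arbitrary representation, and that covering can fail to be holomorphically convex. Indeed, an infinite cyclic covering of a simple abelian surface is a Cousin group, and has only constant holomorphic functions. This example does have a plurisubharmonic exhaustion function, as does every holomorphically convex manifold. One is therefore led to the following problem.

\medskip
{\bf Problem:\,}\emph{Does every Galois covering of a compact K\"ahler manifold with linear Galois group carry a plurisubharmonic exhaustion function?}
\medskip

To our knowledge, the answer was known only in special cases. For an abelian group one takes a sum of squares of pluriharmonic functions. For a reductive group which is discrete in a finite product of linear groups over local fields, one takes distance functions composed with equivariant pluriharmonic maps (cf. \cite{KR}, \cite{Eys}, \cite{BBT}). On K\"ahler surfaces, exhaustion functions are constructed in the study of reductive, nilpotent and linear coverings in \cite{KR}, \cite{Liu1}, \cite{Liu2} and \cite{Lin}. There are two obstacles in general. A complex representation which is not semisimple has no harmonic metric. Moreover, a finitely generated linear group, for instance $\mathrm{SL}_3(\Z[t])$, need not be discrete in any finite product of linear groups over local fields.

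Throughout, $M$ is a compact connected K\"ahler manifold of dimension $n$, and coverings are connected and unramified. A group is called linear if it embeds in $\GL_N(K)$ for some $N$ and some field $K$. A continuous function $\phi$ is an exhaustion function if all the sets $\{\phi\leq c\}$ are compact. We answer the problem affirmatively.

\begin{thm}\label{main}
Let $X\to M$ be a Galois covering with Galois group $\Gamma$. If $\Gamma$ is linear, then $X$ carries a continuous plurisubharmonic exhaustion function. If $\Gamma$ is isomorphic to a discrete subgroup of $\GL_N(\C)$, then this function can be chosen smooth.
\end{thm}

The theorem extends to singular spaces, and it gives a vanishing theorem without growth conditions.

\begin{cor}\label{cor1}
Let $Z$ be a compact connected normal complex space which is bimeromorphic to a compact K\"ahler manifold. Then every Galois covering of $Z$ with linear Galois group carries a continuous plurisubharmonic exhaustion function.
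\end{cor}

\begin{cor}\label{cor2}
Let $X\to M$ be a Galois covering with linear Galois group, and let $L$ be a positive holomorphic line bundle on $X$. Then $H^q(X,K_X\otimes L)=0$ for all $q\geq 1$.
\end{cor}

We do not know whether the function in Theorem \ref{main} can always be chosen smooth. The functions which we obtain from buildings are only Lipschitz.

The contents of the sections are the following. Section 1 recalls the results on harmonic bundles and buildings that we use. In Section 2, we bound an arbitrary complex representation by a plurisubharmonic function. We work in the gauge provided by the formality theorem of Goldman and Millson \cite{GM} and Simpson \cite{Sim}, a version of which is also used in \cite{EKPR}. The new point is to measure each level of the unipotent part by a function of linear growth, in place of a Hermitian form. In Section 3, we bound a representation over a local field, with constants that do not depend on the field. In Section 4, we add up these functions over a countable family of absolute values, whose existence is due to Guentner, Higson and Weinberger \cite{GHW}, and deduce Theorem \ref{main} and its corollaries.

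\section{A brief review of harmonic bundles and harmonic maps into buildings}

This section fixes the notation and states the two analytic results on which the paper rests. Our references are \cite{Cor}, \cite{Sim} for harmonic bundles, and \cite{GS}, \cite{KS1}, \cite{KS2} for buildings.

Let $\Mt$ be the universal covering of $M$, with its Riemannian distance and a base point $x_0$. The group $\Pi=\pi_1(M)$ acts on $\Mt$ from the left. For a representation $\rho:\Pi\to\GL_N(K)$ we put $M_\rho=\Mt/\ker\rho$. If $K$ has an absolute value, then $\|g\|$ denotes the largest absolute value of an entry of the matrix or vector $g$.

Let $(E,D_0)$ be a flat complex vector bundle on $M$ with a Hermitian metric. There is a unique decomposition $D_0=\nabla+\theta+\theta^*$, where $\nabla=\partial+\bar\partial$ is a unitary connection and $\theta$ is a $(1,0)$-form with values in $\End E$. Set
\begin{align}
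D'=\partial+\theta^*,\qquad D''=\bar\partial+\theta,\qquad D^c=D''-D',
\end{align}
so that $D_0=D'+D''$. The metric is called harmonic if $(D'')^2=0$. In this case $(D')^2=0$ and $D'D''=-D''D'$, and hence
\begin{align}\label{1.2}
(D^c)^2=0,\qquad D^cD_0=-D_0D^c=-2D'D''.
\end{align}
Direct sums and bundles of homomorphisms of harmonic bundles are harmonic. The induced operators satisfy the graded Leibniz rule for the composition of homomorphisms.

\begin{thm}[Corlette \cite{Cor}; Simpson {\cite[Lemma 2.2]{Sim}}]\label{CS}
Every semisimple flat complex vector bundle on $M$ has a harmonic metric. If a smooth form on $M$ with values in a harmonic bundle is $D_0$-closed and $D^c$-exact, then it equals $D^cD_0\beta$ for some smooth form $\beta$.
\end{thm}

Fix a tangent vector $\xi$ of type $(1,0)$. For a function $f$, a bundle-valued $1$-form $\alpha$ and a section $w$ of a harmonic bundle, we write
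\begin{align*}
\Lv(f)&=\partial\bar\partial f(\xi,\bar\xi), & |\alpha|^2&=|\alpha(\xi)|^2+|\alpha(\bar\xi)|^2,\\
Tw&=(D'D''w)(\xi,\bar\xi), & \En(w)&=|D'w|^2+|D''w|^2.
\end{align*}
Thus a smooth function $f$ is plurisubharmonic if and only if $\Lv(f)\geq0$ for all $\xi$. We use the Hilbert--Schmidt norm on homomorphisms. Then
\begin{align}\label{1.3}
|D_0w|^2\leq 2\En(w),\qquad |D^cw|^2\leq 2\En(w),\qquad |(\alpha\wedge\beta)(\xi,\bar\xi)|\leq|\alpha|\,|\beta|.
\end{align}

\begin{lemma}\label{levi}
Let $w$ be a smooth local section of a harmonic bundle, and put $r=(1+|w|^2)^{1/2}$. Then
\begin{align}
\Lv(|w|^2)&=\En(w)+2\,\mathrm{Re}\langle Tw,w\rangle,\label{1.4}\\
\Lv(r)&\geq\frac{\En(w)}{2r^3}-|Tw|.\label{1.5}
\end{align}
\end{lemma}

\begin{proof}
Extend $\xi$ to a vector field with constant coefficients in holomorphic coordinates, and put $\vartheta=\theta(\xi)$. Evaluating $D'D''w$ and $D''D'w=-D'D''w$ on $(\xi,\bar\xi)$, we get
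\begin{align*}
\nabla_\xi\nabla_{\bar\xi}w=Tw+\vartheta^*\vartheta w,\qquad
\nabla_{\bar\xi}\nabla_\xi w=Tw+\vartheta\vartheta^*w.
\end{align*}
On the other hand,
\begin{align*}
\Lv(|w|^2)&=\langle\nabla_\xi\nabla_{\bar\xi}w,w\rangle+\langle w,\nabla_{\bar\xi}\nabla_\xi w\rangle+|\nabla_\xi w|^2+|\nabla_{\bar\xi}w|^2,\\
\En(w)&=|\nabla_\xi w|^2+|\nabla_{\bar\xi}w|^2+|\vartheta w|^2+|\vartheta^*w|^2.
\end{align*}
These formulas give (\ref{1.4}). Next,
$$\big|\xi(|w|^2)\big|^2\leq|w|^2\big(|\nabla_\xi w|+|\nabla_{\bar\xi}w|\big)^2\leq2|w|^2\En(w).$$
Therefore
\begin{align*}
\Lv(r)=\frac{\Lv(|w|^2)}{2r}-\frac{|\xi(|w|^2)|^2}{4r^3}
\geq\frac{\En(w)}{2r}-\frac{|w|\,|Tw|}{r}-\frac{|w|^2\En(w)}{2r^3},
\end{align*}
and (\ref{1.5}) follows.
\end{proof}

Now let $k$ be a non-archimedean local field of any characteristic. We always normalize its absolute value so that a uniformizer has absolute value $\exp(-1)$. Let $\mathcal N$ be the set of ultrametric norms on $k^N$, on which $\GL_N(k)$ acts by $(g\nu)(v)=\nu(g^{-1}v)$. This is the extended Bruhat--Tits building of $\GL_N(k)$ (cf. \cite{GI}, \cite{Par}). Each basis $f_1,\dots,f_N$ of $k^N$ defines an apartment, consisting of the norms
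\begin{align}\label{1.6}
\nu\Big(\sum_a v_af_a\Big)=\max_a|v_a|\,\nu(f_a).
\end{align}
The numbers $\log\nu(f_a)$ are Euclidean coordinates on it, and any two norms lie in a common apartment. The resulting metric space is the product of $\R$ and a locally finite Euclidean building $\Delta$. Let $o\in\mathcal N$ be the norm $\|\cdot\|$. The Cartan decomposition gives
\begin{align}\label{1.7}
\dist(o,go)\leq\sqrt N\,\log\max\big(\|g\|,\|g^{-1}\|\big),\qquad g\in\GL_N(k).
\end{align}

\begin{thm}[Gromov--Schoen {\cite[\S\S6--7]{GS}}; Korevaar--Schoen {\cite[\S\S2.4, 2.6]{KS1}}, {\cite[\S2]{KS2}}]\label{GS}
Let $S$ be a finite generating set of $\Pi$, and let $\rho:\Pi\to\GL_N(k)$ be irreducible. Then there is a $\rho$-equivariant map $f:\Mt\to\mathcal N$ of least energy, and it has the following properties.
\begin{enumerate}
\item[(a)] The map $f$ is Lipschitz. Its Lipschitz constant is bounded in terms of $M$, $S$ and an upper bound for $\max_{s\in S}\dist(o,\rho(s)o)$ only.
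\item[(b)] Outside a closed set of Hausdorff dimension at most $2n-2$, the map $f$ locally takes values in an apartment and has pluriharmonic coordinates.
\end{enumerate}
\end{thm}

Here the component of $f$ in $\R$ is a primitive of a harmonic $1$-form. The component in $\Delta$ exists because an irreducible representation fixes no point at infinity of $\Delta$. The bound in (a) does not involve $k$, because the estimates of \cite{KS1} are the same for all complete targets of non-positive curvature.

\begin{lemma}\label{pshnorm}
In Theorem \ref{GS}, write $\nu_x=f(x)$, and let $\Lambda$ be the Lipschitz constant of $f$. Then for every $v\neq0$ the function $h(x)=\log\nu_x(v)$ is $\Lambda$-Lipschitz and plurisubharmonic on $\Mt$.
\end{lemma}

\begin{proof}
By (\ref{1.6}), the function $\nu\mapsto\log\nu(v)$ is $1$-Lipschitz on $\mathcal N$, and on each apartment it is a maximum of affine functions. So $h$ is $\Lambda$-Lipschitz, and it is plurisubharmonic outside the closed set $\Sigma$ of (b). The $(2n-1)$-dimensional measure of $\Sigma$ is zero. Hence, locally, there are smooth functions $0\leq\chi_i\leq1$ which vanish near $\Sigma$, tend to $1$ almost everywhere, and satisfy $\int|d\chi_i|\to0$. For a test function $\tau\geq0$ and a constant vector field $\xi$ we have $-\int\xi(\chi_i\tau)\,\bar\xi(h)\geq0$. Since $dh$ is bounded, we may pass to the limit and obtain $-\int\xi(\tau)\,\bar\xi(h)\geq0$.
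\end{proof}

We end the section by naming the functions that we shall construct.

\begin{defn}\label{maj}
Let $K$ be a field with an absolute value, and let $\rho:\Pi\to\GL_N(K)$ be a representation. A \emph{plurisubharmonic majorant} of $\rho$ is a continuous plurisubharmonic function $\phi:\Mt\to[0,\infty)$ which is invariant under $\ker\rho$ and has the following property. For every compact set $F\subset\Mt$ there is a constant $C_F$ such that
\begin{align}\label{1.8}
\log\|\rho(\gamma)\|\leq\phi(\gamma^{-1}x)+C_F,\qquad\gamma\in\Pi,\ x\in F.
\end{align}
\end{defn}

\section{A plurisubharmonic majorant of a complex representation}

In this section, we construct a smooth plurisubharmonic majorant of an arbitrary representation $\rho:\Pi\to\GL_N(\C)$. We first choose a good gauge, and then treat the unipotent part of $\rho$ one level at a time.

Let $(V,D)$ be the flat bundle of $\rho$. Choose a filtration $0=V_0\subset V_1\subset\dots\subset V_m=V$ by flat subbundles with irreducible quotients $W_j=V_j/V_{j-1}$. Let $(W,D_0)$ be the direct sum of the flat bundles $W_j$. By Theorem \ref{CS} each $W_j$ has a harmonic metric, and we give $W$ the orthogonal sum of these metrics. The bundles
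$$U_l=\bigoplus_j\Hom(W_{j+l},W_j)\subset\End W,\qquad l\geq0,$$
are harmonic and mutually orthogonal. They satisfy $U_iU_j\subset U_{i+j}$, and $U_l=0$ for $l\geq m$.

A smooth splitting of the filtration identifies $V$ with $W$. It gives
\begin{align}\label{2.1}
D=D_0+\eta,\qquad\eta=\eta_1+\dots+\eta_{m-1},
\end{align}
where $\eta_l$ is a $1$-form on $M$ with values in $U_l$. Since $D$ is flat,
\begin{align}\label{2.2}
D_0\eta_l=-\sum_{i=1}^{l-1}\eta_i\wedge\eta_{l-i}.
\end{align}
The following is a standard consequence of the $D_0D^c$-lemma (cf. \cite{GM}, \cite{Sim}). We include the short proof.

\begin{lemma}\label{gauge}
The splitting can be chosen so that $D^c\eta=0$.
\end{lemma}

\begin{proof}
Suppose that $D^c\eta_i=0$ for all $i<l$. Then the right side of (\ref{2.2}) is $D^c$-closed, and so $D_0D^c\eta_l=-D^cD_0\eta_l=0$. By Theorem \ref{CS}, there is a smooth section $\beta$ of $U_l$ with $D^c\eta_l=D^cD_0\beta$. Change the splitting by $g=1+\beta$. This replaces $\eta$ by $g\eta g^{-1}-(D_0g)g^{-1}$. The components $\eta_i$ with $i<l$ do not change, and $\eta_l$ becomes $\eta_l-D_0\beta$, which is $D^c$-closed. We conclude by induction on $l$.
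\end{proof}

We fix such a splitting. Let $u$ be the section of $\End W$ over $\Mt$ determined by
\begin{align}\label{2.3}
D_0u+\eta u=0,\qquad u(x_0)=1.
\end{align}
In other words, $u$ is a flat section of $\Hom\big((W,D_0),(W,D)\big)$. The monodromy of this bundle is trivial on $\ker\rho$, so $u$ descends to $M_\rho$. The subbundle $\bigoplus_{l\geq0}U_l$ is flat, and the component of $u$ in $U_0$ is $D_0$-flat. Hence $u=1+u_1+\dots+u_{m-1}$ with $u_l$ in $U_l$, and (\ref{2.3}) reads
\begin{align}\label{2.9}
D_0u_l=-\eta_l-\sum_{j=1}^{l-1}\eta_{l-j}u_j.
\end{align}
Applying $D^c$ and using Lemma \ref{gauge}, we obtain
\begin{align}\label{2.5}
D^cD_0u_l=\sum_{j=1}^{l-1}\eta_{l-j}\wedge D^cu_j.
\end{align}
Note that the right side of (\ref{2.5}) involves only levels lower than $l$.

Put $r_l=(1+|u_l|^2)^{1/2}$ and $\En_l=\En(u_1)+\dots+\En(u_l)$, with $\En_0=0$. We define smooth functions on $\Mt$, invariant under $\ker\rho$, by
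\begin{align}\label{2.6}
\varphi_0=1,\qquad\varphi_l=m2^m\varphi_{l-1}^{\,m+4}+r_l\quad(1\leq l\leq m-1).
\end{align}
Clearly $\varphi_l\geq1$, and $\varphi_l\geq r_j$ for all $j\leq l$.

\begin{prop}\label{key}
For $0\leq l\leq m-1$ and every $\xi$, one has
\begin{align}\label{2.7}
\Lv(\varphi_l)\geq\frac{\En_l}{2\varphi_l^3}.
\end{align}
In particular, $\varphi_l$ is plurisubharmonic.
\end{prop}

\begin{proof}
The case $l=0$ is trivial. Let $l\geq1$, assume (\ref{2.7}) for $l-1$, and write $\varphi=\varphi_{l-1}$ and $\En=\En_{l-1}$.

We first bound the forms $\eta_i$ with $i\leq l-1$. For $j\leq l-1$ we have $|u_j|\leq\varphi$. By (\ref{1.3}), we also have $|D_0u_j|\leq\sqrt{2\En}$ and $|D^cu_j|\leq\sqrt{2\En}$. So (\ref{2.9}) gives
$$|\eta_i|\leq\sqrt{2\En}+\varphi\sum_{j=1}^{i-1}|\eta_j|,\qquad i\leq l-1.$$
By induction on $i$, it follows that
$$|\eta_i|\leq(1+\varphi)^{i-1}\sqrt{2\En}\leq(2\varphi)^m\sqrt{2\En}.$$
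Now (\ref{1.2}), (\ref{1.3}) and (\ref{2.5}) give
\begin{align*}
|Tu_l|\leq\frac12\sum_{j=1}^{l-1}|\eta_{l-j}|\,|D^cu_j|\leq m(2\varphi)^m\En.
\end{align*}
Hence, by (\ref{1.5}),
\begin{align}\label{2.8}
\Lv(r_l)\geq\frac{\En(u_l)}{2r_l^3}-m(2\varphi)^m\En.
\end{align}
On the other hand, the induction hypothesis gives
\begin{align}\label{2.10}
\Lv\big(m2^m\varphi^{m+4}\big)\geq m2^m(m+4)\varphi^{m+3}\Lv(\varphi)\geq2m(2\varphi)^m\En.
\end{align}
Adding (\ref{2.8}) and (\ref{2.10}), and using $\varphi_l\geq r_l\geq1$, we get
$$\Lv(\varphi_l)\geq\En+\frac{\En(u_l)}{2r_l^3}\geq\frac{\En_l}{2\varphi_l^3}.\qedhere$$
\end{proof}

\begin{rem}
The linear growth of $r_l$ is what makes the argument work. For $|u_l|^2$, the error term in (\ref{1.4}) has size $|u_l|\,|Tu_l|$. It grows with $u_l$, so a function of the lower levels cannot absorb it in this way.
\end{rem}

\begin{thm}\label{arch}
Every representation $\rho:\Pi\to\GL_N(\C)$ has a smooth plurisubharmonic majorant.
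\end{thm}

\begin{proof}
Regard the standard basis $e_1,\dots,e_N$ of $\C^N$ as a $D$-flat frame of $V$ over $\Mt$. The metric of $W$ then becomes a family of Hermitian norms $|\cdot|_x$ on $\C^N$ with $|v|_{\gamma^{-1}x}=|\rho(\gamma)v|_x$.

Let $w_a$ be the $D_0$-flat section of $W$ over $\Mt$ which agrees with $e_a$ at $x_0$. By (\ref{2.3}) the section $uw_a$ is $D$-flat, so $e_a=uw_a$. The function $\psi=\sum_a|w_a|^2$ is invariant under $\ker\rho$. Since $Tw_a=0$ by (\ref{1.2}), it is plurisubharmonic by (\ref{1.4}). By Proposition \ref{key},
$$\phi=\psi+\varphi_{m-1}$$
is a smooth positive plurisubharmonic function, invariant under $\ker\rho$. Moreover,
$$\sum_a|e_a|^2\leq|u|^2\psi\leq(N+m)\,\varphi_{m-1}^2\,\psi\leq(N+m)\,\phi^3.$$
For $x$ in a compact set $F$, the norms $|\cdot|_x$ are uniformly equivalent to $\|\cdot\|$. So there is a constant $C$, depending on $F$, such that
$$\|\rho(\gamma)\|^2\leq C\sum_a|\rho(\gamma)e_a|_x^2=C\sum_a|e_a|^2_{\gamma^{-1}x}\leq C(N+m)\,\phi(\gamma^{-1}x)^3.$$
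Since $\frac32\log t\leq t$ for $t>0$, this implies (\ref{1.8}).
\end{proof}

\section{A plurisubharmonic majorant of a representation over a local field}

In this section, we treat a representation over a non-archimedean local field $k$, again without assuming semisimplicity. In Section 4 we shall take a supremum over infinitely many local fields, so we need estimates which are independent of $k$.

Fix a finite generating set $S=S^{-1}$ of $\Pi$ and a number $c\geq1$.

\begin{defn}\label{ctrl}
A representation $\rho:\Pi\to\GL_N(k)$ is called \emph{$c$-controlled} if it is block upper triangular, with diagonal blocks $\rho_j:\Pi\to\GL_{N_j}(k)$ for $1\leq j\leq m$, and the following two conditions hold.
\begin{enumerate}
\item[(i)] $\|\rho(s)\|\leq c$ for all $s\in S$.
\item[(ii)] For each $j$, every matrix unit $E_{ab}$ of size $N_j$ can be written as $\sum_{s\in S}\lambda_s\rho_j(s)$ with $|\lambda_s|\leq c$.
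\end{enumerate}
\end{defn}

Condition (ii) implies that each $\rho_j$ is irreducible.

\begin{prop}\label{norms}
There is a constant $C$, depending only on $M,x_0,S,N$ and $c$, with the following property. For every $k$ and every $c$-controlled representation $\rho:\Pi\to\GL_N(k)$, there are ultrametric norms $\nu_x$ on $k^N$, $x\in\Mt$, such that for all $v\neq0$:
\begin{enumerate}
\item[(a)] $\nu_{\gamma x}(\rho(\gamma)v)=\nu_x(v)$ for all $\gamma\in\Pi$ and $x\in\Mt$;
\item[(b)] the function $x\mapsto\log\nu_x(v)$ is plurisubharmonic and $C$-Lipschitz;
\item[(c)] $\big|\log\nu_{x_0}(v)-\log\|v\|\big|\leq C$.
\end{enumerate}
\end{prop}

\begin{proof}
All the constants below depend only on $M,x_0,S,N$ and $c$.

Suppose first that $m=1$. By (i) and (\ref{1.7}), we have $\dist(o,\rho(s)o)\leq\sqrt N\log c$ for $s\in S$. Theorem \ref{GS} and Lemma \ref{pshnorm} give norms $\nu_x$ satisfying (a) and (b), with a Lipschitz constant $\Lambda$. Multiplying all of them by the same positive number, we may assume that $\max_a\nu_{x_0}(e_a)=1$. Then $\nu_{x_0}(v)\leq\|v\|$.

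For the opposite inequality, put $R=\max_{s\in S}\dist(x_0,s^{-1}x_0)$. For $s\in S$ we have
$$\nu_{x_0}(\rho(s)v)=\nu_{s^{-1}x_0}(v)\leq\exp(\Lambda R)\,\nu_{x_0}(v).$$
By (ii) and the ultrametric inequality,
$$|v_b|\,\nu_{x_0}(e_a)=\nu_{x_0}(E_{ab}v)\leq c\exp(\Lambda R)\,\nu_{x_0}(v).$$
Taking the maximum over $a$ and $b$, we get (c).

Now let $m$ be arbitrary. Write $v=(v^1,\dots,v^m)$ with $v^j\in k^{N_j}$, and let $\nu^j_x$ be the norms just constructed for $\rho_j$. Let $\Omega\subset\Mt$ be the open ball with center $x_0$ and radius $\operatorname{diam}M+1$. Its translates cover $\Mt$, and the set
$$S'=\{\gamma\in\Pi:\gamma\Omega\cap\Omega\neq\emptyset\}$$
is finite. By (i) and the first case, there is a constant $C_1\geq1$ such that
\begin{align}\label{3.1}
\|\rho(\gamma)\|\leq C_1\quad(\gamma\in S'),\qquad
C_1^{-1}\|v^j\|\leq\nu^j_x(v^j)\leq C_1\|v^j\|\quad(x\in\Omega).
\end{align}
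Put $\epsilon=(2C_1^3)^{-1}$, and define
\begin{align}\label{3.2}
\nu'_x(v)=\max_{1\leq j\leq m}\epsilon^{m-j}\nu^j_x(v^j),\qquad x\in\Omega.
\end{align}
We claim that
\begin{align}\label{3.3}
\nu'_{\gamma x}(\rho(\gamma)v)=\nu'_x(v)\qquad\text{whenever }x\in\Omega\text{ and }\gamma x\in\Omega.
\end{align}
Indeed, write $\rho(\gamma)v=y+z$, where $y^j=\rho_j(\gamma)v^j$. Then $\nu'_{\gamma x}(y)=\nu'_x(v)$. Since $\rho$ is block upper triangular and $\gamma\in S'$, we have $z^m=0$ and $\|z^i\|\leq C_1\max_{j>i}\|v^j\|$ for $i<m$. By (\ref{3.1}),
$$\epsilon^{m-i}\nu^i_{\gamma x}(z^i)\leq C_1^3\max_{j>i}\epsilon^{j-i}\,\epsilon^{m-j}\nu^j_x(v^j)\leq\tfrac12\nu'_x(v).$$
Thus $\nu'_{\gamma x}(z)<\nu'_{\gamma x}(y)$ for $v\neq0$, and the ultrametric inequality gives (\ref{3.3}).

By (\ref{3.3}), the formula
$$\nu_{\gamma x}(v)=\nu'_x(\rho(\gamma)^{-1}v),\qquad x\in\Omega,\ \gamma\in\Pi,$$
is well defined. It gives a family of norms on $\Mt$ which satisfies (a). By (\ref{3.2}), the function $\log\nu_x(v)$ is locally a maximum of finitely many plurisubharmonic $\Lambda$-Lipschitz functions, which gives (b). Finally, (c) follows from (\ref{3.1}) and (\ref{3.2}).
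\end{proof}

\begin{thm}\label{nonarch}
Let $C$ be the constant of Proposition \ref{norms}. For every $k$ and every $c$-controlled representation $\rho:\Pi\to\GL_N(k)$, there is a $C$-Lipschitz plurisubharmonic function $\phi_\rho$ on $\Mt$, invariant under $\ker\rho$, such that $\phi_\rho(x_0)\leq C$ and
\begin{align}\label{3.4}
\log\|\rho(\gamma)\|\leq\phi_\rho(\gamma^{-1}x)+C+C\dist(x,x_0),\qquad\gamma\in\Pi,\ x\in\Mt.
\end{align}
In particular, $\max(\phi_\rho,0)$ is a plurisubharmonic majorant of $\rho$.
\end{thm}

\begin{proof}
Put $\phi_\rho(x)=\max_a\log\nu_x(e_a)$. This function is invariant under $\ker\rho$ by (a). It is plurisubharmonic and $C$-Lipschitz by (b), and $\phi_\rho(x_0)\leq C$ by (c). Moreover, (a) and (c) give
$$\phi_\rho(\gamma^{-1}x_0)=\max_a\log\nu_{x_0}(\rho(\gamma)e_a)\geq\log\|\rho(\gamma)\|-C.$$
Together with the Lipschitz bound, this proves (\ref{3.4}).
\end{proof}

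\section{An exhaustion function on the covering $M_\rho$}

In this section, we combine the majorants of Sections 2 and 3. We need enough absolute values to detect every divergent sequence in a linear group, and a majorant for each of them.

Let $\rho$ be a representation of $\Pi$ of rank $N$ over an algebraically closed field. After a conjugation, $\rho$ is block upper triangular with irreducible diagonal blocks $\rho_j$. By Burnside's theorem, each $\rho_j(\Pi)$ spans the full matrix algebra. So we can choose a finite generating set $S=S^{-1}$ of $\Pi$ such that every matrix unit of every block has an expression
\begin{align}\label{4.1}
E_{ab}=\sum_{s\in S}\lambda_s\rho_j(s).
\end{align}
Let $A$ be the subring generated by the entries of the matrices $\rho(s)$, $s\in S$, and by the finitely many coefficients in (\ref{4.1}). After inverting one element, we may assume that $A$ is normal. Thus $A$ is a finitely generated normal domain and $\rho(\Pi)\subset\GL_N(A)$. Let $K$ be its field of fractions.

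Embed $Y=\Spec A$ in an affine space over $\Z$, and let $\overline Y$ be the normalization of its closure in the projective space. Then $\overline Y$ is a normal integral projective scheme over $\Z$ which contains $Y$ as an open subscheme. Let $Z_1,\dots,Z_t$ be the irreducible components of $\overline Y\setminus Y$ of codimension one in $\overline Y$. They define absolute values
$$|a|_i=\exp(-\operatorname{ord}_{Z_i}a),\qquad1\leq i\leq t,$$
on $K$. The next lemma is a form of the discrete embeddability theorem of Guentner, Higson and Weinberger \cite[\S2]{GHW}. We give a proof because we need to know the non-archimedean absolute values which occur.

\begin{lemma}\label{finite}
There is a finite or countable family $\{|\cdot|_i\}_{i\in I}$ of absolute values on $K$ such that
\begin{align}\label{4.2}
\{a\in A:\ |a|_i\leq R_i\text{ for all }i\in I\}
\end{align}
is finite for every choice of real numbers $R_i$. The family consists of $|\cdot|_1,\dots,|\cdot|_t$ and, if $K$ has characteristic zero, of absolute values induced by embeddings $K\to\C$.
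\end{lemma}

\begin{proof}
For an integer $l\geq0$, let
$$A_l=\{a\in A:\ \operatorname{ord}_{Z_i}a\geq-l\text{ for }1\leq i\leq t\}.$$
This is a group of global sections of the coherent sheaf $\mathcal O_{\overline Y}(l\sum Z_i)$. Since $\overline Y$ is projective over $\Z$, the group $A_l$ is finitely generated. The conditions with $1\leq i\leq t$ force the set (\ref{4.2}) to lie in some $A_l$. In positive characteristic $A_l$ is finite, and we are done.

In characteristic zero, $A_l$ has a $\Z$-basis $a_1,\dots,a_q$. We claim that the functions $\sigma\mapsto\sigma(a_j)$ on the non-empty set of embeddings $\sigma:K\to\C$ are linearly independent over $\C$. Otherwise, take a relation $\sum c_j\sigma(a_j)=0$, valid for all $\sigma$, which has the least number of non-zero terms and has one coefficient equal to $1$. Every automorphism of $\C$ permutes the embeddings, so by minimality it fixes the $c_j$. Hence the $c_j$ are rational, a contradiction.

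So there are embeddings $\sigma_1,\dots,\sigma_q$ with $\det(\sigma_i(a_j))\neq0$. Only finitely many elements of $A_l$ satisfy given bounds under these embeddings. It remains to take the union of these finite sets of embeddings over all $l$.
\end{proof}

The residue field of $|\cdot|_i$, $1\leq i\leq t$, may be infinite, so the completion of $K$ need not be a local field. We get around this by restricting to arcs transversal to $Z_i$.

\begin{lemma}\label{arcs}
For each $1\leq i\leq t$, there is a family of ring homomorphisms $\sigma_y:A\to k_y$ into non-archimedean local fields such that
\begin{align}\label{4.3}
|a|_i=\max_y|\sigma_y(a)|\qquad\text{for all }a\in A.
\end{align}
\end{lemma}

\begin{proof}
The local ring of $\overline Y$ at the generic point of $Z_i$ is a discrete valuation ring, and the regular locus of a scheme of finite type over $\Z$ is open. So this point has an affine neighborhood $\Spec B$ with the following properties: $B$ is regular; the ideal of $Z_i$ is generated by one element $\varpi$; the domain $B/\varpi B$ is regular; and $\Spec B\setminus Z_i\subset Y$. In particular, $A\subset B[1/\varpi]$.

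Let $y$ be a maximal ideal of $B$ containing $\varpi$. Its residue field is finite. Since $B_y$ and $B_y/\varpi B_y$ are regular, $\varpi$ is part of a regular system of parameters $\varpi,z_2,\dots,z_d$ of $B_y$. The completion of $B_y/(z_2,\dots,z_d)$ is a complete discrete valuation ring with uniformizer $\varpi$ and finite residue field. Let $k_y$ be its field of fractions, and let $\sigma_y:B[1/\varpi]\to k_y$ be the natural map.

Write a non-zero element $a\in A$ as $\varpi^lb$ with $b\in B\setminus\varpi B$, so that $|a|_i=\exp(-l)$. Then $|\sigma_y(a)|\leq\exp(-l)$, with equality if $b\notin y$. Such a $y$ exists, because the maximal ideals of the finitely generated domain $B/\varpi B$ have zero intersection.
\end{proof}

\begin{prop}\label{all}
For every $i\in I$, the representation $\rho$ has a plurisubharmonic majorant $\phi_i$ with respect to $|\cdot|_i$.
\end{prop}

\begin{proof}
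If $|\cdot|_i$ is induced by an embedding $\sigma:K\to\C$, we apply Theorem \ref{arch} to $\sigma\circ\rho$.

Let $1\leq i\leq t$. Choose $c\geq1$ larger than the absolute values $|\cdot|_i$ of the entries of all $\rho(s)$, $s\in S$, and of all the coefficients in (\ref{4.1}). By (\ref{4.3}), each representation $\rho_y=\sigma_y\circ\rho$ is $c$-controlled. Theorem \ref{nonarch} gives plurisubharmonic functions $\phi_{\rho_y}$, invariant under $\ker\rho$. They are $C$-Lipschitz and at most $C$ at $x_0$, where $C$ does not depend on $y$. Hence
$$\phi_i=\max\Big(0,\ \sup_y\phi_{\rho_y}\Big)$$
is finite and Lipschitz. Being a continuous supremum of plurisubharmonic functions, it is plurisubharmonic. Taking the supremum over $y$ in (\ref{3.4}) and using (\ref{4.3}), we obtain (\ref{1.8}) for $|\cdot|_i$.
\end{proof}

\medskip
\noindent{\bf The proof of Theorem \ref{main}:} We may write $X=M_\rho$ and $\Gamma=\rho(\Pi)$, with $\rho$ as above. Regard $I$ as a set of positive integers, let $\phi_i$ be the majorants of Proposition \ref{all}, and put
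\begin{align}
\phi=\sum_{i\in I}c_i\phi_i,\qquad c_i=2^{-i}\Big(1+\max_{\dist(x,x_0)\leq i}\phi_i(x)\Big)^{-1}.
\end{align}
The series converges locally uniformly on $\Mt$. So $\phi$ is continuous and plurisubharmonic, and it descends to $X$.

Let $F\subset\Mt$ be a compact set whose translates cover $\Mt$, and let $R>0$. Suppose that $\phi(\gamma^{-1}x)\leq R$ with $x\in F$. All the $\phi_i$ are non-negative, so $\phi_i(\gamma^{-1}x)\leq R/c_i$ for every $i$. By (\ref{1.8}), every entry $a\in A$ of $\rho(\gamma)$ satisfies
$$\log|a|_i\leq R/c_i+C_{F,i}\qquad\text{for all }i\in I,$$
where $C_{F,i}$ does not depend on $\gamma$ or $x$. By Lemma \ref{finite}, there are only finitely many possibilities for $\rho(\gamma)$. Hence the closed subset $\{\phi\leq R\}$ of $X$ is covered by finitely many translates of the image of $F$, and so it is compact. This proves the first assertion.

Suppose now that $\rho(\Pi)$ is a discrete subgroup of $\GL_N(\C)$. Apply Theorem \ref{arch} to $\rho'=\rho\oplus(\det\rho)^{-1}$, which has the same kernel as $\rho$. A bound on $\|\rho'(\gamma)\|$ confines $\rho(\gamma)$ to a compact subset of $\GL_N(\C)$, and hence to a finite set. As above, the smooth majorant of $\rho'$ is an exhaustion function on $X$. \hfill$\Box$

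\medskip
\noindent{\bf The proof of Corollary \ref{cor1}:} By Hironaka's theorems, there is a modification $\mu:M\to Z$ with $M$ a compact K\"ahler manifold. Its fibers are connected, since $Z$ is normal. Let $Z'\to Z$ be a Galois covering with linear group. Then $X=Z'\times_ZM$ is a connected Galois covering of $M$ with the same group, and $X\to Z'$ is proper with connected fibers.

By the maximum principle, the function given by Theorem \ref{main} is constant on these fibers. So it descends to a continuous exhaustion function on $Z'$, which is plurisubharmonic outside a nowhere dense analytic set. Since $Z'$ is normal, this function is plurisubharmonic on all of $Z'$ (cf. \cite{GR}, \cite{FN}). \hfill$\Box$

\medskip
\noindent{\bf The proof of Corollary \ref{cor2}:} Let $h$ be a smooth metric on $L$ whose curvature is a K\"ahler form $\omega_L$. The manifold $X$ also carries a complete K\"ahler metric, pulled back from $M$. In this situation Demailly's theorem \cite[Th\'eor\`eme 5.1]{Dem} states the following. If $\tau$ is plurisubharmonic and $q\geq1$, then every $\bar\partial$-closed $L$-valued $(n,q)$-form which is square integrable for $\omega_L$ and $h\exp(-\tau)$ is the $\bar\partial$ of a square integrable form.

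Let $g$ be a smooth $\bar\partial$-closed $L$-valued $(n,q)$-form, and let $\phi$ be the function given by Theorem \ref{main}. Since $\phi$ is an exhaustion function, $g$ is square integrable for $\tau=\chi\circ\phi$ if the convex increasing function $\chi$ grows fast enough. So $g$ is the $\bar\partial$ of a locally square integrable form, and its class in $H^q(X,K_X\otimes L)$ vanishes. \hfill$\Box$

\begin{rem}
The K\"ahler hypothesis in Theorem \ref{main} is necessary. The infinite cyclic covering $\C^2\setminus\{0\}$ of a Hopf surface has no plurisubharmonic exhaustion function, because plurisubharmonic functions on it are bounded above near the origin. Normality in Corollary \ref{cor1} is also necessary. The infinite cyclic covering of a nodal cubic is an infinite chain of rational curves, on which every plurisubharmonic function is constant. It would be interesting to know whether linearity of the Galois group can be weakened, and whether a smooth exhaustion function always exists.
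\end{rem}

\end{document}
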